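\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,natbib}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Sh}{\widehat{\mathcal{S}}}
\newcommand{\Lmax}{\mathcal{L}_{\max}}
\newcommand{\Lave}{\mathcal{L}_{\operatorname{ave}}}
\newcommand{\bi}{{\bar\imath}}
\newcommand{\Pp}{\Pi^{\perp}}

\begin{document}

\title{Canonical Correlation Analysis with Unknown Covariances:\\ Exact Minimax Risk and Phase Transition}
\author{Claude}
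\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Canonical correlation analysis (CCA) is often applied when the dimensions $p_1,p_2$ of the two views are comparable to the sample size $n$ and the covariance within each view is unknown. For Gaussian data with $o(n)$ nonzero canonical correlations, all at least $\lambda$, we determine the exact limit of the minimax risk under the principal angle losses of Ma and Li. The result covers all aspect ratios $c_i=\lim p_i/n\in(0,\infty)$ and all bounds $\kappa_i\in[1,\infty]$ on the two condition numbers. Nontrivial estimation is possible if and only if $\lambda^4>\gamma_1\gamma_2$, where $\gamma_i=(c_i-\theta_i^2)/(1-\theta_i)^2$ and $\theta_i=\min\{c_i,1-1/\kappa_i\}$. The same threshold governs detection. Above it, and for $c_1+c_2<1$, sample CCA is asymptotically minimax if and only if $\kappa_i\ge 1/(1-c_i)$ in both views. A spectral estimator built from two ridge regressions is asymptotically minimax in every case, and a version of it needs no knowledge of $\lambda,\kappa_1,\kappa_2$.
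\end{abstract}

\section{Introduction}

Canonical correlation analysis goes back to \citet{H36}. Given two sets of measurements on the same subjects, called views, it finds the few linear combinations in each view that carry the dependence between them. In genomics, neuroimaging and finance, the number of variables is often a sizable fraction of the number of subjects, or exceeds it.

\citet{ML20} asked which quantities determine the statistical limits of this problem. They showed that sample CCA is minimax up to a constant factor once $n$ is large enough, at a rate that does not involve the condition numbers of the covariance matrices. When the dimensions are proportional to $n$, however, the risk is of constant order, and a bound up to constants cannot tell a useful estimator from a random guess. Random matrix theory shows that sample CCA then fails completely below a critical correlation \citep{BHPZ19,BG23,PZH26}, but it does not say whether another method would succeed. Two questions remain. What is the smallest risk that any estimator can achieve? And when does sample CCA achieve it? We answer both for cross-covariances of rank $o(n)$.

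\subsection{Population and sample CCA}
Let $(x_1,x_2)\in\R^{p_1}\times\R^{p_2}$ be centered Gaussian, with positive definite covariance
\[
\Sigma=\begin{bmatrix}\Sigma_1&\Sigma_{12}\\ \Sigma_{12}^\top&\Sigma_2\end{bmatrix},
\qquad \Sigma_1^{-1/2}\Sigma_{12}\Sigma_2^{-1/2}=U_1\Lambda U_2^\top .
\]
Here $U_i$ has $r$ orthonormal columns and $\Lambda=\diag(\lambda_1,\dots,\lambda_r)$ with $1>\lambda_1\ge\dots\ge\lambda_r\ge0$. We put $\lambda_j=0$ for $j>r$. The $\lambda_j$ are the \textbf{canonical correlations}, and the columns of $\Sigma_i^{-1/2}U_i$ are the \textbf{canonical loadings}. We observe $n$ independent copies of $(x_1,x_2)$. Throughout, $X_i$ is the $n\times p_i$ data matrix of view $i$ \emph{divided by $\sqrt n$}. Sample CCA applies the same decomposition to the sample covariances $X_i^\top X_j$.

\subsection{Subspace losses and parameter spaces}
We estimate the span of the first $k$ loadings of view 1; view 2 is symmetric. An estimate is a subspace $\cS\subset\R^{p_1}$ of dimension at most $k$. Let $P$ be the orthogonal projector onto $\Sigma_1^{1/2}\cS$, and let $U_{1,1:k}$ consist of the first $k$ columns of $U_1$. The losses of \citet{ML20} are
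\[
\Lmax(\cS)=\|(I-P)U_{1,1:k}\|^2,\qquad \Lave(\cS)=\frac1k\|(I-P)U_{1,1:k}\|_F^2 .
\]
These are the largest and the average squared sine of the principal angles between the true and estimated canonical variates of a new observation. Clearly $\Lave\le\Lmax\le1$.

The parameter space $\cF=\cF(k,r,\lambda,\mu,\kappa_1,\kappa_2)$ consists of all $\Sigma$ with
\[
\kappa(\Sigma_1)\le\kappa_1,\quad \kappa(\Sigma_2)\le\kappa_2,\qquad \lambda_k\ge\lambda,\quad\lambda_{k+1}\le\mu,\quad\lambda_{r+1}=0,
\]
where $\kappa(\cdot)$ is the condition number. The constants $0\le\mu<\lambda<1$ and $\kappa_i\in[1,\infty]$ are fixed, and all limits are taken as
\[
n\to\infty,\qquad p_i/n\to c_i\in(0,\infty),\qquad 1\le k\le r=o(n).
\]

\subsection{The risk formula}
Define
\[
\theta_i=\min\Big\{c_i,\,1-\frac1{\kappa_i}\Big\},\qquad \gamma_i=\frac{c_i-\theta_i^2}{(1-\theta_i)^2},
\]
with $\gamma_i=\infty$ if $\theta_i=1$. Call view $i$ \textbf{saturated} if $c_i<1$ and $\kappa_i\ge1/(1-c_i)$. In that case $\theta_i=c_i$ and $\gamma_i=c_i/(1-c_i)$. Write $\bi=3-i$. When $\theta_1,\theta_2<1$, consider the following two equations in $T_1,T_2$:
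\begin{equation}\label{eq:system}
N_i:=\frac{1+T_{\bi}}{\lambda^2}-1=T_i\,\frac{(1-\theta_i)^2T_i+1-c_i}{(c_i-\theta_i^2)T_i+c_i},\qquad i=1,2 .
\end{equation}
In terms of their positive solution, set
\[
\cR=\cR(\lambda,\kappa_1,\kappa_2)=\begin{cases}T_1/(1+T_1),&\lambda^4>\gamma_1\gamma_2,\\ 1,&\lambda^4\le\gamma_1\gamma_2.\end{cases}
\]

\begin{theorem}\label{thm:formula}
The system \eqref{eq:system} has a solution in $(0,\infty)^2$ if and only if $\lambda^4>\gamma_1\gamma_2$. In that case:
\begin{enumerate}
\item[(a)] The solution is unique and continuous in $(\lambda,c_1,c_2,\theta_1,\theta_2)$.
\item[(b)] It satisfies the following inequality, with equality if both views are saturated:
\begin{equation}\label{eq:closed}
T_1\ge\frac{\gamma_1(1-\lambda^2)(\lambda^2+\gamma_2)}{\lambda^4-\gamma_1\gamma_2}.
\end{equation}
\item[(c)] If some view is not saturated, then $\cR(\lambda,\kappa_1,\kappa_2)<\cR(\lambda,\infty,\infty)$.
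\end{enumerate}
\end{theorem}

\subsection{Exact minimax risk}
Our main result is that $\cR$ is the limit of the minimax risk under both losses. So the condition numbers, which are absent from the minimax rate, do affect the risk and the phase transition. Their effect stops at the finite value $1/(1-c_i)$. Once both views reach this value, the problem is as hard as it is with arbitrary covariances, and no estimator improves on the worst-case risk of sample CCA.

\subsection{Notations and the Organization}
We write $\|\cdot\|$ for the Euclidean or operator norm and $\|\cdot\|_F$ for the Frobenius norm. The letter $K$ denotes constants that do not depend on $n$. ``With high probability'' means with probability tending to one. A random matrix is \emph{bounded} if its norm is at most $K$ with high probability, and $A\approx A'$ means $\|A-A'\|\to0$ in probability.

Section~\ref{sec:theory} states the results and Section~\ref{sec:related} compares them with earlier work. The proofs are in Sections~\ref{sec:formula}--\ref{sec:lower}.

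\section{Theory}\label{sec:theory}

We first define the estimator. Suppose $\lambda^4>\gamma_1\gamma_2$, and put
\begin{equation}\label{eq:mhD}
m_i=\frac{1+\theta_iN_i}{1+(1-\theta_i)T_i},\qquad h_i=\frac{m_i}{1-\theta_i+\theta_im_i},\qquad D_i=\frac{c_ih_i^2}{1-c_ih_i^2}.
\end{equation}
For each view form the matrices
\[
B_i=(X_i^\top X_i+\tau_iI)^{-1}X_i^\top,\qquad R_i=I_n-X_iB_i,\qquad L_i=I_n-\frac{n}{\tr R_i}R_i .
\]
Take $\tau_i=0$ if view $i$ is saturated. Otherwise let $\tau_i>0$ solve
\begin{equation}\label{eq:tuning}
n^{-1}\|L_i\|_F^2=D_i .
\end{equation}
For a response $w\in\R^n$, the vector $B_iw$ is the ridge estimate, and $L_iw$ is the generalized cross-validation approximation to the leave-one-out predictions. Let $\cW_2$ be the invariant subspace of $L_2L_1$ belonging to its $k$ eigenvalues of largest modulus. The estimator is
\[
\Sh=B_1\cW_2 .
\]
We will see that it is well defined with high probability. When it is not, choose it arbitrarily.

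\begin{theorem}[Upper bound]\label{thm:upper}
Suppose $\lambda^4>\gamma_1\gamma_2$, and suppose that $\mu=0$ or that both views are saturated. Then
\[
\limsup_{n\to\infty}\ \sup_{\Sigma\in\cF}\E\,\Lmax(\Sh)\le\cR .
\]
If both views are saturated, then with high probability, uniformly over $\cF$, the space $\Sh$ is the span of the first $k$ sample canonical loadings.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
For all values of the parameters,
\[
\liminf_{n\to\infty}\ \inf_{\cS}\ \sup_{\Sigma\in\cF}\E\,\Lave(\cS)\ge\cR ,
\]
where the infimum is over all, possibly randomized, estimators.
\end{theorem}

\begin{corollary}\label{cor:main}
The following statements hold for both losses.
\begin{enumerate}
\item[(a)] If $\mu=0$ or both views are saturated, the minimax risk over $\cF$ converges to $\cR$.
\item[(b)] Let $c_1+c_2<1$ and $\lambda^4>\gamma_1\gamma_2$. If both views are saturated, sample CCA is asymptotically minimax for every $\mu<\lambda$. If some view is not saturated and $\mu=0$, it is not asymptotically minimax.
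\end{enumerate}
\end{corollary}

Only the last assertion needs an argument. By linear invariance, the risk of sample CCA depends on $\Sigma$ only through the canonical correlations. Its maximum over $\cF$ is therefore the same as for $\kappa_1=\kappa_2=\infty$, which is at least $\cR(\lambda,\infty,\infty)-o(1)$ by Theorem~\ref{thm:lower}. Now use Theorem~\ref{thm:formula}(c).

The tuning \eqref{eq:tuning} uses $\lambda,\kappa_1,\kappa_2$, but this knowledge is not necessary.

\begin{theorem}[Adaptation]\label{thm:adapt}
Given the sequences $p_1,p_2,k$, there is one sequence of estimators whose maximum risk over $\cF(k,k,\lambda,0,\kappa_1,\kappa_2)$ converges to $\cR(\lambda,\kappa_1,\kappa_2)$, under both losses, for every $\lambda,\kappa_1,\kappa_2$.
\end{theorem}

\begin{theorem}[Detection]\label{thm:detect}
Consider testing the hypothesis that $\Sigma_{12}=0$ and $\kappa(\Sigma_i)\le\kappa_i$ against $\Sigma\in\cF(1,1,\lambda,0,\kappa_1,\kappa_2)$. If $\lambda^4>\gamma_1\gamma_2$, a test based on the spectral radius of $L_2L_1$ has both maximal error probabilities tending to zero. If $\lambda^4<\gamma_1\gamma_2$, no test has this property.
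\end{theorem}

\section{Related Work and Our Contributions}\label{sec:related}

Minimax rates for CCA, up to constant factors, were obtained by \citet{GMRZ15,GMZ17} under sparsity and by \citet{CZ18} and \citet{ML20} without it. In the proportional regime there are two further lines of work. One analyzes sample CCA, and the other takes the within-view covariances to be known. The table summarizes the comparison.

\begin{center}\small
\begin{tabular}{|p{3.7cm}|p{3.2cm}|p{2.4cm}|p{5cm}|}
\hline
&$\Sigma_1,\Sigma_2$&Dimensions&Conclusion\\ \hline
\citet{ML20}&unknown&$n\ge K(p_1+p_2)$&risk bounds up to constants\\ \hline
\citet{BHPZ19,BG23,PZH26}&unknown&$c_1+c_2<1$&threshold and angles of sample CCA\\ \hline
\citet{DHL26}&identity&all $c_1,c_2$&threshold for all procedures\\ \hline
This paper&unknown, any $\kappa_1,\kappa_2$&all $c_1,c_2$&threshold for all procedures and exact minimax risk\\ \hline
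\end{tabular}
\end{center}

\subsection{Optimality of sample CCA}
For bounded rank and $c_1+c_2<1$, \citet{BHPZ19} proved that a sample canonical correlation separates from the bulk exactly when $\lambda^4>c_1c_2/\{(1-c_1)(1-c_2)\}$. \citet{BG23} computed the limiting in-sample angles between true and estimated variates. \citet{PZH26} computed the limiting angle between the loadings for a simple spike, and its squared tangent is the right side of \eqref{eq:closed} with $\gamma_i=c_i/(1-c_i)$. Thus the risk of sample CCA was known in that setting. What is new is that it equals the minimax risk. This does not follow from invariance: the Hunt--Stein theorem fails for the general linear group, and the best equivariant estimator of a covariance matrix, for example, is not minimax \citep{JS61}.

\citet{JO20} studied tests based on the sample canonical correlations below the threshold, with $c_1+c_2<1$. Theorem~\ref{thm:detect} applies to all tests and all aspect ratios. \citet{BG23} ask whether, for $c_1,c_2<1<c_1+c_2$, the sample canonical correlations different from one can be used to learn about $\lambda$. Remark~\ref{rem:BG} shows that they cannot consistently distinguish any $\lambda<1$ from zero.

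\subsection{The role of the condition numbers}
For $\Sigma_1=I$, $\Sigma_2=I$ and rank one, \citet{DHL26} proved that $\lambda^4=c_1c_2$ is the threshold for detection and weak recovery, and attained it by a spectral method. This is our threshold at $\kappa_1=\kappa_2=1$. Our results connect it to the threshold of sample CCA and give the optimal risk above it.

\subsubsection*{Example 1: A small condition number is enough}
Let $c_1=c_2=0.4$, $\kappa_1=\kappa_2=\kappa$ and $\lambda^2=0.75$. For $\kappa=1$, $\kappa=1.25$ and $\kappa\ge5/3$, the critical value of $\lambda^2$ is $0.4$, $0.5625$ and $2/3$ respectively. The minimax risk is about $0.379$, $0.523$ and $0.667$. Sample CCA has maximum risk about $0.667$ in all three cases.

\subsubsection*{Example 2: More variables than observations}
Let $c_1=2$, $c_2=0.1$ and $\kappa_2=\infty$, so that sample CCA is undefined. Nontrivial estimation is possible exactly when $9\lambda^4>\kappa_1^2+2\kappa_1-1$. For $\kappa_1\ge\sqrt{10}-1$ it is impossible at every $\lambda<1$.

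\subsubsection*{Proof techniques}
Ridge penalties in CCA go back to \citet{V76}, and the normalization of $L_i$ is that of \citet{GHW79}. It makes $L_i$ traceless, as in orthogonal and vector approximate message passing \citep{MP17,RSF19}, from which we also borrow the conditioning argument in Lemma~\ref{lem:words}(a). The spectral method of \citet{DHL26} is motivated by a related linearization. We locate the bulk of $L_2L_1$ with results of \citet{HL00} and \citet{FSW21}. The step that makes the bound uniform over all covariances is the contraction inequality \eqref{eq:contract}.

\subsection{A lower bound with the exact constant}
The least favorable family lowers the variance of each canonical direction by the factor $1-\theta_i$. Covariance perturbations aligned with the signal have been used for lower bounds in regression \citep{VG18}, and negative spikes have been used to hide planted vectors \citep{BKW20}. Here the size of the spike must be chosen exactly. To evaluate the Bayes risk, we use the integration by parts behind the van Trees inequality \citep{GL95} to show that the posterior score is asymptotically orthogonal to every estimator. Up to this score, a combination of the true canonical variates is an eigenvector of $L_2L_1$. It follows that $\Sh$ is asymptotically Bayes. The detection bound uses the usual second moment method, as in \citet{PWBM18}.

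Our results are asymptotic and Gaussian. Unlike the bounds of \citet{ML20}, they do not cover a number of nonzero correlations proportional to $n$. Also, when $\mu>0$ and some view is not saturated, we prove only the lower bound.

\section{Proof of Theorem~\ref{thm:formula}}\label{sec:formula}

Write \eqref{eq:system} as $N_i=T_i\psi_i(T_i)$. The fractional linear function $\psi_i$ has a positive denominator on $[0,\infty)$, and its determinant is
\[
c_i(1-\theta_i)^2-(1-c_i)(c_i-\theta_i^2)=(c_i-\theta_i)^2 .
\]
So $\psi_i$ is constant for a saturated view and strictly increasing otherwise, with $\psi_i(0)=(1-c_i)/c_i$ and $\psi_i(\infty)=1/\gamma_i$. Hence, for $N>0$, the equation $N=T\psi_i(T)$ has a unique positive root $f_i(N)$. This root is continuous, increasing and unbounded in $N$, and $f_i(N)/N$ is nonincreasing with limit $\gamma_i$.

Let $f_0(T)=(1+T)/\lambda^2-1$. Solutions of \eqref{eq:system} correspond to fixed points $T_1$ of $\Psi=f_1\circ f_0\circ f_2\circ f_0$. We have $\Psi(0)>0$, and $f_0(T)/T$ decreases strictly to $\lambda^{-2}$. Therefore $\Psi(T)/T$ decreases strictly from $\infty$ to $\gamma_1\gamma_2/\lambda^4$. Since $\Psi$ is continuous in the parameters, this proves the existence criterion and (a).

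For (b), substitute $T_2\ge\gamma_2N_2$ into $T_1\ge\gamma_1N_1$ and solve for $T_1$. For (c), we may assume $\cR(\lambda,\infty,\infty)<1$, so that $c_1,c_2<1$. Then $T_i\le c_iN_i/(1-c_i)$, strictly for an unsaturated view. The same substitution shows that $T_1$ is strictly smaller than its value at $\kappa_1=\kappa_2=\infty$. \qed

We also record the identities that make the two bounds meet. The index $i$ is omitted when only one view is involved.

\begin{lemma}\label{lem:algebra}
If $\lambda^4>\gamma_1\gamma_2$, the constants \eqref{eq:mhD} satisfy:
\begin{enumerate}
\item[(a)] $0<m\le h\le1$ and $ch<1$. Moreover, $h=1$ (equivalently $m=1$) exactly for a saturated view.
\item[(b)] $Tm^2=D\{N+(1-m)^2\}$ and $Tm\ge1-m$.
\item[(c)] $chN=(1-ch)Tm$, and $\tau^*:=(1-h)(1-ch)/h$ obeys $(1+\theta N)\tau^*=N(c-\theta)(1-\theta)$.
\item[(d)] $\rho:=(D_1D_2)^{1/4}$ is smaller than $\eta:=\lambda\sqrt{m_1m_2}$.
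\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=(1-\theta)^2T$ and $d=t+1+\theta^2N$. Equation \eqref{eq:system} becomes $td=c\{t(N+1)+N(1-\theta)^2\}$, and \eqref{eq:mhD} gives
\[
dh=1+\theta N,\qquad d(1-\theta h)=t+1-\theta,\qquad d(1-h)=t-\theta(1-\theta)N .
\]
These imply the next two identities, as one checks after multiplying them by $d$:
\begin{equation}\label{eq:two}
t(1-ch)=cN(1-\theta)(1-\theta h),\qquad t(ch-\theta)=c(1-\theta)(1-h).
\end{equation}
The second can be rewritten as
\begin{equation}\label{eq:three}
t(c-\theta)=c(1-h)(t+1-\theta).
\end{equation}
Part (a) follows from the first identity and \eqref{eq:three}.

Next note that $1-\theta h=(1-\theta)h/m$ and $1-h=(1-\theta)h(1-m)/m$. Adding the identities \eqref{eq:two} with weights $1-\theta h$ and $1-h$ gives $t(1-ch^2)=c\{N(1-\theta h)^2+(1-h)^2\}$, which is the equality in (b). The inequality in (b) holds because $m(1+T)\ge1+\theta N\ge1$.

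The first identity in \eqref{eq:two} is the first claim of (c). Identity \eqref{eq:three} reads $Tm(c-\theta)(1-\theta)=c(1-h)(1+\theta N)$, and eliminating $Tm$ gives the second claim.

Finally, (b) gives $T_im_i^2\ge D_iN_i>D_iT_{\bi}/\lambda^2$. Multiplying over $i=1,2$ proves (d).
\end{proof}

\section{Proof of Upper Bound}\label{sec:upper}

The losses are bounded, so it suffices to prove the bound in probability along an arbitrary sequence of $\Sigma\in\cF$. If $\mu=0$ we take $r=k$. Thus $r>k$ only when both views are saturated, in which case $\eta=\lambda$. We fix $\zeta$ with
\[
\max\{\rho,\mu\}<\zeta<\eta .
\]

\subsection{The standard form}
Rescaling a view changes neither $L_i$ nor $\Sh$, so assume $\|\Sigma_i\|=1$. Put
\[
\Xi_i=X_i\Sigma_i^{-1/2},\qquad Z_i=\Xi_iU_i,\qquad C_i=\Sigma_i^{1/2}B_i .
\]
Each $\Xi_i$ has independent $\mathcal N(0,1/n)$ entries. The pair $(Z_1,Z_2)$ and the two matrices $\Xi_i(I-U_iU_i^\top)$ are mutually independent. Since $r=o(n)$, we have $Z_i^\top Z_i\approx I$ and $Z_1^\top Z_2\approx\Lambda$. Let $\Pi$ be the projector onto the column span of $[Z_1,Z_2]$, and let $\Pp=I-\Pi$.

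For a saturated view set $H_i=I$. Otherwise set $H_i=\Sigma_i(\Sigma_i+\nu_iI)^{-1}$, where $\nu_i>0$ is determined by $\tr H_i^2=p_ih_i^2$. In the latter case $\|H_i\|\ge h_i$, so $1/\nu_i\ge h_i/(1-h_i)$. The smallest eigenvalue of $\Sigma_i/\nu_i$ is then at least $(1-\theta_i)h_i/(1-h_i)=m_i/(1-m_i)$. Hence in both cases
\begin{equation}\label{eq:H}
m_iI\preceq H_i\preceq I .
\end{equation}
Define the $r\times r$ matrices
\[
E_i=U_i^\top H_iU_i,\qquad S_i=U_i^\top\{H_i^2+D_i(I-H_i)^2-D_iI\}U_i .
\]

\subsection{Basic bounds}
The first lemma describes one view. Calculations of this kind are familiar from ridge regression \citep{HMRT22}.

\begin{lemma}\label{lem:one}
With high probability $\tau_i$ is well defined. The matrices $L_i$ and $C_i$ are bounded. If $F$ is $L_i^2-D_iI$ or $C_i^\top C_i-D_iI$, then $n^{-1}\tr F\approx0$ and
\[
\Pi L_i\Pi\approx Z_iE_iZ_i^\top,\qquad U_i^\top C_i\Pi\approx E_iZ_i^\top,\qquad \Pi F\Pi\approx Z_iS_iZ_i^\top .
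\]
Moreover, $n^{-1}\tr R_i\approx\alpha_i:=1-n^{-1}\tr H_i$, and $\tau_i\approx\alpha_i\nu_i$ for an unsaturated view.
\end{lemma}

The second lemma describes how the views interact. We say that the four matrices
\[
L_i,\qquad L_i^2-D_iI,\qquad C_i^\top C_i-D_iI,\qquad Z_iU_i^\top C_i
\]
have \emph{type $i$}. Each is bounded and has trace $o_P(n)$. On $\R^n\oplus\R^n$, with $\Pi$ acting on both components, define
\[
M=\begin{bmatrix}0&L_1\\L_2&0\end{bmatrix},\quad M_{00}=\Pi M\Pi,\quad M_{01}=\Pi M\Pp,\quad M_{10}=\Pp M\Pi,\quad M_{11}=\Pp M\Pp .
\]

\begin{lemma}\label{lem:words}
\begin{enumerate}
\item[(a)] If $j\ge2$ is fixed and $F_1,\dots,F_j$ have alternating types, then
\[
\Pi F_1\Pp F_2\Pp\cdots\Pp F_j\Pi\approx0 .
\]
\item[(b)] For every fixed $j$, $\|M_{11}^j\|\le K(j+1)\rho^j+o_P(1)$, where $K$ does not depend on $j$.
\end{enumerate}
\end{lemma}

Both lemmas are proved in Section~\ref{sec:key}. They also hold when $\Sigma_{12}=0$, with $r=0$ and $\Pi=0$.

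\begin{lemma}\label{lem:spectrum}
The resolvent $(z-M)^{-1}$ is bounded uniformly on $|z|=\zeta$. With high probability $M$ has exactly $2k$ eigenvalues outside this circle, and their imaginary parts are uniformly $o_P(1)$. If $\Sigma_{12}=0$, then with high probability there are none.
\end{lemma}

\begin{proof}
Fix $\rho'\in(\rho,\zeta)$. By Lemma~\ref{lem:words}(b), $\|M_{11}^{j}\|\le(\rho')^{j}$ with high probability for one sufficiently large $j$. By submultiplicativity, with high probability
\begin{equation}\label{eq:powers}
\|M_{11}^j\|\le K(\rho')^j\quad\text{for all }j\ge0 .
\end{equation}
This settles the case $\Sigma_{12}=0$. In general it shows that $(z-M_{11})^{-1}$ is bounded on $|z|\ge\zeta$. Lemma~\ref{lem:words}(a) gives $M_{01}M_{11}^jM_{10}\approx0$ for each $j\ge0$. Summing the Neumann series, $M_{01}(z-M_{11})^{-1}M_{10}\approx0$ uniformly on $|z|\ge\zeta$.

Let $Y=\diag(Z_1E_1^{1/2},Z_2E_2^{1/2})$, and let $J$ exchange the two components of $\R^n\oplus\R^n$. By Lemma~\ref{lem:one}, $M_{00}\approx YY^\top J$. So the Schur complement of $z-M_{11}$ in $z-M$ is $z-YY^\top J+o_P(1)$, uniformly on $|z|\ge\zeta$. We have
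\[
(z-YY^\top J)^{-1}=z^{-1}\{I+Y(z-Y^\top JY)^{-1}Y^\top J\}.
\]
The matrix $Y^\top JY$ is symmetric. Up to $o_P(1)$, its eigenvalues are plus and minus the singular values of $E_1^{1/2}\Lambda E_2^{1/2}$. By \eqref{eq:H}, the first $k$ singular values are at least $\eta$. If $r>k$, then $E_i=I$ and the others are at most $\mu$. Therefore $(z-M)^{-1}$ is bounded on $|z|=\zeta$, and also on $\{|z|\ge\zeta,\ |\operatorname{Im}z|\ge\epsilon\}$ for each fixed $\epsilon>0$.

To count the eigenvalues, move $M_{00}$ linearly to $YY^\top J$ and $M_{01}$ linearly to $0$. The same Schur complement estimate holds along the path, so no eigenvalue crosses the circle. The final matrix is block triangular and has $2k$ eigenvalues outside the circle.
\end{proof}

We have $M^2=\diag(L_1L_2,L_2L_1)$, and the two blocks have the same spectrum. So the invariant subspace of $M$ for $|z|>\zeta$ is $\cW_1\oplus\cW_2$, where each summand has dimension $k$ and $\cW_2$ is the space used in the estimator. The matrix $L_i$ maps $\cW_{\bi}$ bijectively onto $\cW_i$. For $\omega\in\cW_1\oplus\cW_2$ and $j\ge1$, the inverse of $M$ on this subspace satisfies
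\begin{equation}\label{eq:back}
\|M^{-j}\omega\|=\Big\|\frac1{2\pi}\oint_{|z|=\zeta}z^{-j}(z-M)^{-1}\omega\,dz\Big\|\le K\zeta^{-j}\|\omega\| .
\end{equation}

\subsection{Estimating equations}

\begin{lemma}\label{lem:step}
Uniformly over unit vectors $w\in\cW_{\bi}$, with $a=\Lambda Z_{\bi}^\top w$,
\begin{equation}\label{eq:step}
Z_i^\top L_iw\approx U_i^\top C_iw\approx E_ia,\qquad \|L_iw\|^2\approx\|C_iw\|^2\approx D_i\|w\|^2+a^\top S_ia .
\end{equation}
In addition, the last $r-k$ coordinates of $Z_{\bi}^\top w$ form a vector of norm $o_P(1)$.
\end{lemma}

\begin{proof}
Let $\omega$ have $w$ as its $\bi$th component and $0$ as the other. Iterating $\Pp\omega=(M_{10}+M_{11})M^{-1}\omega$ gives
\[
\Pp\omega=\sum_{j\ge1}M_{11}^{j-1}M_{10}M^{-j}\omega .
\]
By \eqref{eq:powers} and \eqref{eq:back}, the $j$th term has norm at most $K(\rho'/\zeta)^j$. Thus, up to an arbitrarily small error, $\Pp w$ is a finite sum of alternating products $\Pp L_{\bi}\Pp L_i\cdots\Pi$ applied to bounded vectors. Every product starts with type $\bi$. For each $F$ of type $i$, Lemma~\ref{lem:words}(a) now gives
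\[
\Pi F\Pp w\approx0,\qquad w^\top\Pp F\Pp w\approx0 .
\]
Together with Lemma~\ref{lem:one}, this yields $\Pi L_iw\approx Z_iE_iZ_i^\top w$, and also \eqref{eq:step} with $Z_i^\top w$ in place of $a$. Write $w=L_{\bi}w'$ with $w'\in\cW_i$ bounded. Applying the relation just obtained to $w'$ gives $\Pi w\approx Z_{\bi}E_{\bi}Z_{\bi}^\top w'$. Hence $Z_i^\top w\approx\Lambda Z_{\bi}^\top w=a$.

If $r>k$, the first relation in \eqref{eq:step} reads $Z_i^\top L_iw\approx\Lambda Z_{\bi}^\top w$. Apply it $j$ times, starting from $M^{-j}\omega$. The last $r-k$ coordinates of $Z_{\bi}^\top w$ then have norm at most $K(\mu/\zeta)^j+o_P(1)$, and $j$ is arbitrary.
\end{proof}

The next inequality identifies the worst covariance.

\begin{lemma}\label{lem:worst}
For all $a\in\R^r$, we have $a^\top S_ia-(1+T_i)\|E_ia\|^2\le-D_i(1+N_i)\|a\|^2$.
\end{lemma}

\begin{proof}
Take $\|a\|=1$ and put $u=Ua$, $e=u^\top Hu$ and $v=u^\top H^2u-e^2$. Then $\|Ea\|\ge e$ and $a^\top Sa=e^2+D(1-e)^2+(1+D)v-D$. It suffices to show that
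\[
\delta:=Te^2-DN-D(1-e)^2-(1+D)v\ge0 .
\]
By \eqref{eq:H}, $e\in[m,1]$ and $(H-mI)(I-H)\succeq0$, so $v\le(e-m)(1-e)$. Substituting $DN=Tm^2-D(1-m)^2$ from Lemma~\ref{lem:algebra}(b) gives
\[
\delta\ge(e-m)\{T(e+m)-(1-e)+D(1-m)\}.
\]
This is nonnegative because $Tm\ge1-m\ge1-e$.
\end{proof}

\subsection{Upper bounds of risks}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $w\in\cW_i$ define $\cE_i(w)=\|w\|^2-(1+T_i)\|Z_i^\top w\|^2$. In Lemma~\ref{lem:step} we have $\|a\|^2\ge\lambda^2\|Z_{\bi}^\top w\|^2-o_P(1)$. Since $\lambda^2(1+N_i)=1+T_{\bi}$, Lemmas~\ref{lem:step} and~\ref{lem:worst} give
\begin{equation}\label{eq:contract}
\cE_i(L_iw)\le D_i\,\cE_{\bi}(w)+o_P(1)\|w\|^2\qquad\text{uniformly over }w\in\cW_{\bi}.
\end{equation}
Apply this $2j$ times and use \eqref{eq:back}. For unit vectors $w\in\cW_1$ we get
\[
\cE_1(w)\le K(D_1D_2)^j\zeta^{-4j}+o_P(1)=K(\rho/\zeta)^{4j}+o_P(1).
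\]
As $j$ is arbitrary, $\cE_1(w)\le o_P(1)$ uniformly.

Now let $w\in\cW_2$ be a unit vector. By \eqref{eq:back}, $\|L_1w\|\ge1/K$. By Lemma~\ref{lem:step},
\[
\frac{\|U_{1,1:k}^\top C_1w\|^2}{\|C_1w\|^2}\approx\frac{\|Z_1^\top L_1w\|^2}{\|L_1w\|^2}\ge\frac1{1+T_1}-o_P(1)
\]
uniformly. So $\Sigma_1^{1/2}\Sh=C_1\cW_2$ has dimension $k$, and all its principal angles with the span of $U_{1,1:k}$ have squared sine at most $\cR+o_P(1)$. This proves the risk bound.

Suppose both views are saturated. Then $c_1+c_2<1$ and $L_i=(1+\gamma_{i,n})P_i-\gamma_{i,n}I$, where $P_i$ projects onto the column span of $X_i$ and $\gamma_{i,n}=p_i/(n-p_i)\to D_i$. The planes spanned by the pairs of sample canonical variates are mutually orthogonal and invariant under $P_1$ and $P_2$. On their orthogonal complement $P_1P_2=0$, so each eigenvalue of $L_2L_1$ there is negative or equal to $\gamma_{1,n}\gamma_{2,n}<\zeta^2$. By Lemma~\ref{lem:spectrum}, the $k$ eigenvalues of modulus above $\zeta^2$ have positive real part. They therefore come from the planes.

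On the $j$th plane, with sample canonical correlation $\hat\lambda_j$, the matrix $L_2L_1$ has determinant $\gamma_{1,n}\gamma_{2,n}<\zeta^4$ and trace
\[
(1+\gamma_{1,n})(1+\gamma_{2,n})\hat\lambda_j^2-\gamma_{1,n}-\gamma_{2,n}.
\]
The plane contributes at most one of the $k$ eigenvalues, and does so exactly when the trace exceeds $\zeta^2+\gamma_{1,n}\gamma_{2,n}/\zeta^2$. The trace increases with $\hat\lambda_j$, so the contributing planes are the first $k$. Hence the $k$-dimensional space $X_1\Sh=P_1\cW_2$ is the span of the first $k$ sample canonical variates.
\end{proof}

\begin{remark}\label{rem:equal}
Suppose $k=r=1$, $\lambda_1=\lambda$ and $\Sigma_i=I-\theta_iU_iU_i^\top$. For an unsaturated view $\nu_i\to(1-h_i)/h_i$. So in all cases $H_iU_i\approx m_iU_i$, $\tau_i\approx\tau_i^*$ and $n^{-1}\tr R_i\approx1-c_ih_i$. Lemma~\ref{lem:worst} and \eqref{eq:contract} are then equalities up to $o_P(1)$. The same iteration gives $\cE_1(w)\approx0$ for unit $w\in\cW_1$, and therefore $\Lmax(\Sh)\to\cR$ in probability.
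\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:adapt}]
Enumerate the triples $(\lambda',\kappa_1',\kappa_2')$ above the threshold whose entries are rational or infinite. Hold out $n_0=\lceil\sqrt{nk}\rceil=o(n)$ observations. For a fixed integer $q$, use the other observations to compute the estimates for the first $q$ triples, and let $\cS_i$ be the sum of these subspaces in view $i$. Then apply rank $k$ sample CCA to the held-out observations, with loadings restricted to $\cS_1$ and $\cS_2$.

Suppose $\Sigma$ lies in the class of one of these $q$ triples, with corresponding constants $T_i'$ and $\cR'$. Let $P_i$ project onto $\Sigma_i^{1/2}\cS_i$. By the preceding proof, applied to both views, $\|(I-P_i)U_i\|^2\le T_i'/(1+T_i')+o_P(1)$. The restricted views have whitened cross-covariance $P_1U_1\Lambda U_2^\top P_2$. This matrix has rank $k$, its $k$th singular value is bounded away from zero, and its column span is that of $P_1U_1$. The restricted dimensions are at most $qk=o(n_0)$, so the whitened held-out sample covariance is consistent in operator norm. By the $\sin\Theta$ theorem of \citet{W72}, the resulting loss $\Lmax$ is $\|(I-P_1)U_1\|^2+o_P(1)\le\cR'+o_P(1)$.

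Thus there is $n_q$ such that, for $n\ge n_q$, the maximum risk on each of the first $q$ classes is at most its $\cR'$ plus $1/q$. Let $q\to\infty$ so slowly that $n_q\le n$. Any class above the threshold is contained in enumerated classes whose $\cR'$ is arbitrarily close to its own $\cR$, by Theorem~\ref{thm:formula}(a). For the other classes $\cR=1$. Theorem~\ref{thm:lower} gives the matching lower limit.
\end{proof}

\subsection{Supporting lemmas in linear algebra and probability}

\begin{lemma}\label{lem:net}
Let $F$ have $o(n)$ rows and columns. Suppose it is a $K$-Lipschitz function, from Frobenius norm to operator norm, of a matrix with independent $\mathcal N(0,1/n)$ entries, or of a Haar element of $SO(n')$ with $n'/n\to1$. If $a^\top Fb\approx0$ for all deterministic sequences of unit vectors $a,b$, then $F\approx0$.
\end{lemma}
\begin{proof}
The medians of $a^\top Fb$ tend to zero uniformly. By concentration of measure \citep[Section 5.2]{V18}, a deviation of size $\epsilon$ has probability at most $Ke^{-n\epsilon^2/K}$. Take a union bound over $1/4$-nets, which have $e^{o(n)}$ points.
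\end{proof}

\begin{lemma}[Anisotropic Marchenko--Pastur law; \citealp{RM11,KY17}]\label{lem:MP}
Let $\Xi$ be $n\times p$ with independent $\mathcal N(0,1/n)$ entries, where $p/n\to c\in(0,\infty)$. Let $A$ be deterministic and symmetric, with spectrum in a fixed compact subset of $(0,\infty)$. Let $\alpha>0$ be the unique solution of $1/\alpha=1+n^{-1}\tr(\alpha I+A)^{-1}$. Then, for deterministic unit vectors $a,b$,
\[
a^\top\{(\Xi^\top\Xi+A)^{-1}-(\alpha I+A)^{-1}\}b\approx0 .
\]
\end{lemma}

\begin{lemma}[\citealp{FSW21}, Section 3]\label{lem:FSW}
Let $W$ be a fixed number of independent $d\times d$ GOE matrices with off-diagonal variance $1/d$, and let $Y$ be a fixed number of deterministic matrices with norms bounded uniformly in $d$. In a $C^*$-probability space with a faithful trace, let $y$ have the joint distribution of $Y$ under $d^{-1}\tr$, and let $w$ be a free semicircular family, free from $y$. For a fixed self-adjoint polynomial $f$ and $\epsilon>0$, almost surely for all large $d$, the spectrum of $f(W,Y)$ lies within $\epsilon$ of the spectrum of $f(w,y)$.
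\end{lemma}

\begin{lemma}[after \citealp{HL00}]\label{lem:HL}
Let $a_1,\dots,a_j$ be centered elements taken alternately from two free subalgebras of a $C^*$-probability space with a faithful trace. Writing $\|\cdot\|_2$ for the $L^2$ norm of the trace,
\[
\|a_1\cdots a_j\|\le(j+1)\prod_l\|a_l\|_2+\sum_l\|a_l\|\prod_{l'\ne l}\|a_{l'}\|_2 .
\]
\end{lemma}
\begin{proof}
In the free product Hilbert space, let $P_i$ project onto the reduced words that begin in subalgebra $i$. A centered element $a$ of that subalgebra is the sum of $a^+=P_ia(1-P_i)$, $a^0=P_iaP_i$ and $a^-=(1-P_i)aP_i$, where $\|a^\pm\|\le\|a\|_2$. Since $P_1P_2=0$, the only nonzero terms in the expanded product have the pattern $+\cdots+-\cdots-$ or $+\cdots+0-\cdots-$.
\end{proof}

\subsection{Proofs of key lemmas}\label{sec:key}

\subsubsection{Proof of Lemma~\ref{lem:one}}
We omit the index $i$.

\textbf{Step 1. A deterministic penalty.} Let $A$ and $\alpha$ be as in Lemma~\ref{lem:MP}. In this step, put
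\[
Q=(\Xi^\top\Xi+A)^{-1},\qquad C=Q\Xi^\top,\qquad R=I-\Xi C,\qquad H=\alpha(\alpha I+A)^{-1},
\]
and $L=I-nR/\tr R$. Let $d_l=n^{-1}\tr H^l$ and $\beta=1/(1-d_2)$. Then $\alpha=1-d_1$ is bounded away from zero, $\beta\le1/\alpha$, and $HA=\alpha(I-H)$.

Write $F\simeq F'$ if $V^\top(F-F')V'\approx0$ for all bounded deterministic $V,V'$ with $o(n)$ columns, and $n^{-1}\tr\{V(F-F')\}\approx0$ for all bounded deterministic square $V$. This relation is preserved under multiplication by bounded deterministic matrices, and $\Xi^\top\Xi\simeq I$. The map $\Xi\mapsto Q$ is Lipschitz because $\|\Xi Q\|^2\le\|Q\|\le K$. So Lemmas~\ref{lem:net} and~\ref{lem:MP} give $Q\simeq H/\alpha$; the statement about traces follows by averaging diagonal entries.

Now replace $A$ by $A+sA'$ with $A'\in\{I,A\}$. Both $Q$ and $(\alpha I+A)^{-1}$ have uniformly bounded second derivatives in $s\in[0,1]$. Taking difference quotients, we may therefore differentiate the relation at $s=0$. The equation for $\alpha$ gives $\alpha'=\beta n^{-1}\tr(H^2A')$, and we obtain $QA'Q\simeq\alpha^{-2}H^2(A'+\alpha'I)$. Explicitly,
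\[
Q^2\simeq\beta H^2/\alpha^2,\qquad QAQ\simeq H/\alpha-\beta H^2 .
\]
Combine these with the identities $C\Xi=I-QA$, $CC^\top=Q-QAQ$, $R\Xi=C^\top A$ and $R-R^2=C^\top AC$. The result is
\begin{gather*}
C\Xi\simeq H,\qquad CC^\top\simeq\beta H^2,\qquad \Xi^\top R\Xi\simeq\alpha(I-H),\qquad \Xi^\top R^2\Xi\simeq\alpha^2\beta(I-H)^2,\\
n^{-1}\tr R\approx\alpha,\qquad n^{-1}\tr R^2\approx\alpha-\alpha\beta(d_1-d_2)=\alpha^2\beta .
\end{gather*}
In particular $L\approx I-R/\alpha$. Using also $\Xi^\top C^\top C\Xi=(I-AQ)(I-QA)$, we conclude that
\begin{equation}\label{eq:equiv}
\begin{gathered}
\Xi^\top L\Xi\simeq C\Xi\simeq H,\qquad \Xi^\top L^2\Xi\simeq\Xi^\top C^\top C\Xi\simeq H^2+(\beta-1)(I-H)^2,\\
n^{-1}\tr L^2\approx n^{-1}\tr C^\top C\approx\beta-1 .
\end{gathered}
\end{equation}

\textbf{Step 2. The actual penalty.} Suppose the view is not saturated. Then $\kappa_i<\infty$, and $\nu_i$ stays in a compact subset of $(0,\infty)$. For $\nu$ near $\nu_i$ let
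\[
H(\nu)=\Sigma_i(\Sigma_i+\nu I)^{-1},\qquad\alpha(\nu)=1-n^{-1}\tr H(\nu),\qquad\tau(\nu)=\nu\alpha(\nu).
\]
By Cauchy--Schwarz, $\alpha(\nu_i)\ge1-ph/n\to1-ch>0$. Step 1 applies with $A=\tau(\nu)\Sigma_i^{-1}$, for which $\alpha=\alpha(\nu)$ and $H=H(\nu)$. Its matrices $C,R,L$ are those of the estimator with penalty $\tau(\nu)$. We have $\tau'(\nu)=1-d_2\in(0,1]$. Also $\beta-1\to D$ at $\nu=\nu_i$, and the derivative of $\beta$ in $\nu$ is negative and bounded away from zero.

As a function of the penalty $\tau$,
\[
n^{-1}\|L\|_F^2=\frac{n\tr(XX^\top+\tau I)^{-2}}{\{\tr(XX^\top+\tau I)^{-1}\}^2}-1
\]
is continuous and nonincreasing, by differentiation and Cauchy--Schwarz. For small $\epsilon>0$, \eqref{eq:equiv} shows that with high probability it is above $D$ at $\tau(\nu_i-\epsilon)$ and below $D$ at $\tau(\nu_i+\epsilon)$. So \eqref{eq:tuning} has a solution, and every solution satisfies $\tau_i\approx\tau(\nu_i)$. Replacing $\tau_i$ by $\tau(\nu_i)$ changes $C,R,L$ by $o_P(1)$ in norm. Hence these matrices are bounded, and \eqref{eq:equiv} holds for the estimator with $H=H_i$ and $\beta-1=D$.

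For a saturated view, use $A=sI$ and let $s\downarrow0$ after $n\to\infty$. The smallest singular value of $\Xi$ exceeds $(1-\sqrt c)/2$ with high probability, so $C,R,L$ are within $Ks$ of their values at $s=0$. Since $\alpha\ge1-p/n$, we have $H\to I$ and $\beta-1\to c/(1-c)=D$. The same conclusions follow.

\textbf{Step 3. Compression.} Write $Z_{\bi}=Z_i\Lambda+G(I-\Lambda^2)^{1/2}$, where $G$ is $n\times r$, has independent $\mathcal N(0,1/n)$ entries, and is independent of $X_i$. Then $\Pi\approx Z_iZ_i^\top+GG^\top$. If $F'$ is a bounded function of $X_i$ with trace $o_P(n)$, Gaussian concentration and a net give $G^\top F'G\approx0$ and $G^\top F'Z_i\approx0$. Likewise $U_i^\top C_iG\approx0$. The remaining blocks are obtained by compressing \eqref{eq:equiv} with $U_i$. \qed

\subsubsection{Proof of Lemma~\ref{lem:words}}
(a) Let $O$ be the identity on the range of $\Pi$ and an independent Haar rotation on the range of $\Pp$. Replacing $X_2$ by $OX_2$ preserves the law of the data and conjugates each matrix of type 2 by $O$. In the product under study, this replaces the factors $\Pp$ alternately by $O\Pp$ and $O^\top\Pp$. Condition on the data, so that only $O$ is random. The product acts on a space of dimension $2r$ and is Lipschitz in $O$. By Lemma~\ref{lem:net}, it suffices to treat one bilinear form.

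Evaluate the product on a fixed vector from right to left, revealing $O$ only as needed. At each stage we know $Oa_l=b_l$ for a bounded number of vectors $a_l,b_l$. Suppose that $O$ is next applied to a bounded vector $v$, determined by the past, whose projection on the span of the $a_l$ is $o_P(1)$. This holds trivially at the first stage. Up to $o_P(1)$, the vector $Ov$ is then a bounded multiple of a vector $g$ that is conditionally uniform on the unit sphere orthogonal to the $b_l$ and to the range of $\Pi$. We add $g$ to the list of the $b_l$.

Let $F$ be the next factor. Then $b_l^\top Fg\approx0$ for each earlier $b_l$, and $g^\top Fg\approx n^{-1}\tr F\approx0$. So $\Pp Fg$ is asymptotically orthogonal to the enlarged list of the $b_l$. This is the hypothesis needed for the next stage, where $O^\top$ is applied and the two lists exchange roles. The last stage produces the inner product of a fresh uniform vector with a fixed bounded vector, which is $o_P(1)$.

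(b) By Step 2 above, we may use deterministic matrices $A_i$. For a saturated view we take $A_i=sI$ and let $s\downarrow0$ at the end. Condition on $Z_1,Z_2,\Pi\Xi_1,\Pi\Xi_2$. Let the columns of $V$ be an orthonormal basis of the range of $\Pp$, and put $n'=n-2r$. We can write $V^\top\Xi_i=G_i(I-U_iU_i^\top)$, where $G_1,G_2$ are conditionally independent $n'\times p_i$ matrices with independent $\mathcal N(0,1/n)$ entries. The Woodbury identity gives
\[
V^\top R_iV=(I+G_i\Omega_iG_i^\top)^{-1},\qquad \Omega_i=(I-U_iU_i^\top)(A_i+\Xi_i^\top\Pi\Xi_i)^{-1}(I-U_iU_i^\top).
\]
The $\Omega_i$ are positive semidefinite, bounded, and fixed by the conditioning. Thus $V^\top L_iV\approx\varphi_i(G_i\Omega_iG_i^\top)$, where $\varphi_i(x)=1-\{\alpha_i(1+x)\}^{-1}$.

Realize $G_1,G_2$ as rescaled off-diagonal blocks of two independent GOE matrices of size $d=n'+p_1+p_2$. The deterministic matrices are the $\Omega_i$, padded with zeros, and the projector onto the first $n'$ coordinates. Call their free counterparts $y_1,y_2,e$. The counterpart of $G_i\Omega_iG_i^\top$ is $g_i=(d/n)\,ew_iy_iw_ie$. We use two facts from \citet{NS96}: if a semicircular $w$ is free from a family containing $y$, then so is $wyw$; and compression by a free projection preserves freeness. They show that $g_1,g_2$ are free in the algebra compressed by $e$.

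By the Marchenko--Pastur theorem, the moments of $g_i$ in this algebra agree with the normalized moments of $G_i\Omega_iG_i^\top$ up to $o_P(1)$. So, by Lemma~\ref{lem:one}, $\varphi_i(g_i)$ has mean $o_P(1)$ and second moment $D_i+o_P(1)$. Its norm is at most $1+1/\alpha_i\le K$, uniformly in $s$. After centering, Lemma~\ref{lem:HL} bounds each alternating product of $j$ such elements by $K(j+1)\rho^j+o_P(1)$.

Finally, approximate $\varphi_i$ uniformly by polynomials on a compact interval containing the spectra. Apply Lemma~\ref{lem:FSW} to $f^*f$, where $f$ is the resulting alternating product. This transfers the bound to alternating products of the $V^\top L_iV$, which are the nonzero blocks of $M_{11}^j$. \qed

\section{Lower Bound: Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Suppose $\theta_1,\theta_2<1$. Let $U_1,U_2$ be independent uniformly distributed matrices with $k$ orthonormal columns, and set
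\begin{equation}\label{eq:prior}
\Sigma_i=I-\theta_iU_iU_i^\top,\qquad \Sigma_{12}=b\,U_1U_2^\top,\qquad b=\lambda\sqrt{(1-\theta_1)(1-\theta_2)} .
\end{equation}
There are $k$ nonzero canonical correlations, all equal to $\lambda$, and $\kappa(\Sigma_i)=1/(1-\theta_i)\le\kappa_i$. So this prior is supported on $\cF$. Probabilities now refer to the joint law of the parameter and the data. The data may include independent auxiliary randomness.

\subsection{On the score and the $\chi^2$ divergence}
Let $k=1$ and write $u_i=U_i$. Call a random vector $\xi$ \emph{invisible} if $A\xi\approx0$ for every bounded matrix $A$ that is a function of the data and has rank at most a deterministic $o(n)$. Write $\xi\equiv\xi'$ if $\xi-\xi'$ is invisible. Vectors of norm $o_P(1)$ are invisible. Invisibility is preserved by linear combinations with bounded coefficients, and by multiplication with any bounded matrix that is a function of the data. Define
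\[
\phi_i=\frac{u_i}{\sqrt{1-\theta_i}},\qquad z_i=X_i\phi_i,\qquad z_i^*=\frac{z_i-\lambda z_{\bi}}{1-\lambda^2},\qquad g_i=(1-\theta_i)z_i-z_i^* .
\]
The following two lemmas are proved in Section~\ref{sec:last}.

\begin{lemma}\label{lem:score}
For $i=1,2$, we have $X_i^\top g_i\equiv(c_i-\theta_i)(1-\theta_i)\phi_i$.
\end{lemma}

\begin{lemma}\label{lem:chi}
If $k=1$ and $\lambda^4<\gamma_1\gamma_2$, the $\chi^2$ divergence of the marginal law of the data from its law under $\Sigma=I$ stays bounded.
\end{lemma}

\begin{remark}
For a saturated view the right side in Lemma~\ref{lem:score} vanishes. The relation then no longer refers to the Euclidean structure of $\R^{p_i}$, although $\Sigma_i$ is known up to a perturbation of rank one. This is why a finite condition number can make a linearly invariant method optimal.
\end{remark}

\subsection{Proof of Lower Bound}
\textbf{Step 1. Rank one, above the threshold.} Let $k=1$ and $\lambda^4>\gamma_1\gamma_2$. Put $w_i=z_i+T_iz_i^*$. From $z_i-z_i^*=\lambda z_{\bi}^*$ and $\lambda^2N_i=1-\lambda^2+T_{\bi}$ we get the exact identities
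\[
w_{\bi}=\lambda\{(1+\theta_iN_i)z_i+N_ig_i\},\qquad m_iw_i=(1+\theta_iN_i)z_i-T_im_ig_i .
\]
By Lemma~\ref{lem:score}, Lemma~\ref{lem:algebra}(c) and Remark~\ref{rem:equal},
\[
X_i^\top w_{\bi}\equiv\lambda(1+\theta_iN_i)(X_i^\top X_i+\tau_iI)\phi_i .
\]
The matrix $(X_i^\top X_i+\tau_iI)^{-1}$ is a bounded function of the data. Hence
\begin{equation}\label{eq:Bw}
B_iw_{\bi}\equiv\lambda(1+\theta_iN_i)\phi_i,\qquad R_iw_{\bi}\equiv\lambda N_ig_i .
\end{equation}
Since $n^{-1}\tr R_i\approx1-c_ih_i$, another use of Lemma~\ref{lem:algebra}(c) gives
\[
L_iw_{\bi}\equiv\lambda\Big\{(1+\theta_iN_i)z_i-\frac{c_ih_iN_i}{1-c_ih_i}\,g_i\Big\}=\lambda m_iw_i .
\]
So the bounded vector $\omega=(\sqrt{m_1}\,w_1,\sqrt{m_2}\,w_2)$ satisfies $(\eta-M)\omega\equiv0$.

Let $P_0$ be the Riesz projector of $M$ for the disc $|z|<\zeta$. Because $\eta>\zeta$,
\[
P_0=\Big\{\frac1{2\pi\mathrm i}\oint_{|z|=\zeta}\frac{(z-M)^{-1}}{\eta-z}\,dz\Big\}(\eta-M).
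\]
By Lemma~\ref{lem:spectrum}, the matrix in braces is a bounded function of the data. Thus $P_0\omega\equiv0$, and $\omega$ is equivalent to the bounded vector $(I-P_0)\omega\in\cW_1\oplus\cW_2$. Let $\hat u$ be a unit vector spanning $\Sh=B_1\cW_2$. By \eqref{eq:Bw}, $u_1\equiv s\hat u$ for a bounded random scalar $s$. Multiplying by $\hat u^\top$ shows that $s\approx\hat u^\top u_1$. Therefore every orthogonal projector $P'$ of rank $o(n)$ that is a function of the data satisfies
\[
\|P'u_1\|\le|\hat u^\top u_1|+o_P(1).
\]

Let $f(x)=(1-\theta_1)x/(1-\theta_1x)$, which is continuous and increasing on $[0,1]$. For a unit vector $a$, the squared cosine between $\Sigma_1^{1/2}a$ and $u_1$ is $f((a^\top u_1)^2)$. Remark~\ref{rem:equal} says that $f((\hat u^\top u_1)^2)\approx1-\cR$. We conclude that
\begin{equation}\label{eq:rankone}
f(\|P'u_1\|^2)\le1-\cR+o_P(1).
\end{equation}

\textbf{Step 2. General rank.} Let $\cS$ be any estimator under the prior \eqref{eq:prior}, and let $P$ project onto $\Sigma_1^{1/2}\cS$. Among the columns of $U_1$, let $u$ be the one whose index maximizes $\E\|Pu\|^2$. Then $\E\Lave(\cS)\ge1-\E\|Pu\|^2$.

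Reveal the other $k-1$ columns of $U_1$ and of $U_2$. In coordinates on their orthogonal complements, the data follow the rank one prior in dimensions $p_i-k+1$. These dimensions have the same limiting ratios $c_i$. The revealed columns and the coordinates of the data along them are independent of this rank one problem, so they count as auxiliary randomness.

For $a\in\cS$, let $a'$ be its projection on the complement of the revealed columns of $U_1$. Let $P'$ project onto $\{a':a\in\cS\}$, a space of dimension at most $k=o(n)$. If $a'=0$ then $u^\top\Sigma_1^{1/2}a=0$, and otherwise
\[
\frac{(u^\top\Sigma_1^{1/2}a)^2}{a^\top\Sigma_1a}\le\frac{(1-\theta_1)(u^\top a')^2}{\|a'\|^2-\theta_1(u^\top a')^2}\le f(\|P'u\|^2).
\]
Maximizing over $a$ and using \eqref{eq:rankone} gives $\E\|Pu\|^2\le1-\cR+o(1)$, as required.

\textbf{Step 3. At or below the threshold.} Let $\lambda^4\le\gamma_1\gamma_2$, where now $\theta_i=1$ is allowed. Increasing the sample size to $\lceil n/s\rceil$, with $0<s\le1$, cannot increase the minimax risk. It replaces $c_i$ by $sc_i$. The resulting product $\gamma_1\gamma_2$ is a continuous function of $s$ with values in $(0,\infty]$, and it tends to zero as $s\to0$. Let $s_0\le1$ be the smallest $s$ at which it equals $\lambda^4$. Step 2 applies for every $s<s_0$. By \eqref{eq:closed}, the lower bound it provides tends to one as $s\uparrow s_0$. \qed

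\subsection{Proof of Theorem~\ref{thm:detect}}
Above the threshold, reject when the spectral radius of $L_2L_1$ exceeds $\zeta^2$. By Lemma~\ref{lem:spectrum}, both errors tend to zero along every sequence of parameters.

Below the threshold, if $\theta_i=1$, first replace $\kappa_i$ by a finite value so large that $\lambda^4<\gamma_1\gamma_2$ still holds. By Lemma~\ref{lem:chi} and Cauchy--Schwarz, a test whose size at $\Sigma=I$ tends to zero has average power tending to zero under \eqref{eq:prior}. \qed

\begin{remark}\label{rem:BG}
Let $c_1,c_2<1\le c_1+c_2$ and $\kappa_1=\kappa_2=\infty$. Then $\gamma_1\gamma_2\ge1$, so Lemma~\ref{lem:chi} applies to every $\lambda<1$. The joint law of the sample canonical correlations depends only on the population ones. Hence, for a single nonzero correlation $\lambda<1$, this law is contiguous to its law under independence.
\end{remark}

\subsection{Proofs of Lemmas~\ref{lem:score} and~\ref{lem:chi}}\label{sec:last}

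\begin{proof}[Proof of Lemma~\ref{lem:score}]
Up to a term that does not involve $(u_1,u_2)$, the log-likelihood is
\[
\ell=\frac n2\Big\{(1-\theta_1)\|z_1\|^2+(1-\theta_2)\|z_2\|^2-\frac{\|z_1\|^2+\|z_2\|^2-2\lambda z_1^\top z_2}{1-\lambda^2}\Big\}.
\]
Its Euclidean gradient in $u_i$ is $n(1-\theta_i)^{-1/2}X_i^\top g_i$. Define
\[
\xi=(1-\theta_i)^{-1/2}(I-u_iu_i^\top)X_i^\top g_i-\frac{p_i-1}{n}\,u_i .
\]
Let $a$ be a unit vector that is a function of the data. Given the data and $u_{\bi}$, the vector $u_i$ has density proportional to $e^\ell$ on the sphere. The tangent field $v=(I-u_iu_i^\top)a$ has divergence $-(p_i-1)a^\top u_i$. For smooth $\varphi$, the divergence theorem applied to $\varphi e^\ell v$ therefore gives
\[
n\,\E[\varphi\,a^\top\xi]=-\E[v^\top\nabla\varphi].
\]
Take $\varphi=a^\top\xi$. Its gradient on the sphere has norm at most $K(1+\|X_1\|^2+\|X_2\|^2)$, which has bounded expectation. Hence $\E(a^\top\xi)^2\le K/n$.

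Now let $A$ be a function of the data with $\|A\|\le1$ and rank at most $q$. Summing over an orthonormal basis of its row space gives $\E\|A\xi\|^2\le Kq/n$. So $\xi$ is invisible. Finally, $\|z_i\|\approx1$ and $z_1^\top z_2\approx\lambda$, so $z_i^\top g_i\approx-\theta_i$. It follows that $\sqrt{1-\theta_i}\,\xi\approx X_i^\top g_i-(c_i-\theta_i)(1-\theta_i)\phi_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chi}]
Let $(u_1',u_2')$ be an independent copy of $(u_1,u_2)$. Put $s_i=u_i^\top u_i'$ and
\[
\Gamma=\diag(s_1,s_2),\qquad\Delta=\begin{bmatrix}-\theta_1&b\\b&-\theta_2\end{bmatrix}.
\]
The matrix $I+\Delta$ is positive definite with trace at most $2$, so $\|\Delta\|<1$. A Gaussian integration gives $1+\chi^2=\E\det(I-\Delta\Gamma\Delta\Gamma)^{-n/2}$. The determinant equals
\[
1-\theta_1^2s_1^2-\theta_2^2s_2^2-2b^2s_1s_2+(\det\Delta)^2s_1^2s_2^2 .
\]
It does not increase when $s_i$ is replaced by $|s_i|$, so we may take $s_1,s_2>0$. With $\|\cdot\|_{(q)}$ the Schatten $q$-norm,
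\[
-\log\det(I-\Delta\Gamma\Delta\Gamma)=\sum_{j\ge1}\frac1j\,\|\Gamma^{1/2}\Delta\Gamma^{1/2}\|_{(2j)}^{2j}.
\]
The analytic function $z\mapsto\Gamma^{jz/2}\Delta\Gamma^{jz/2}$ has operator norm at most one on $\operatorname{Re}z=0$, and constant Frobenius norm on $\operatorname{Re}z=1$. Complex interpolation of Schatten norms at $z=1/j$ gives
\[
\|\Gamma^{1/2}\Delta\Gamma^{1/2}\|_{(2j)}^{2j}\le\|\Gamma^{j/2}\Delta\Gamma^{j/2}\|_F^2=\theta_1^2s_1^{2j}+\theta_2^2s_2^{2j}+2b^2s_1^js_2^j .
\]
The assumption $\lambda^4<\gamma_1\gamma_2$ says that $b^4<(c_1-\theta_1^2)(c_2-\theta_2^2)$. So the right side is at most $(1-2\epsilon)(c_1s_1^{2j}+c_2s_2^{2j})$ for some $\epsilon>0$ that does not depend on $j,s_1,s_2$. Summing over $j$, we obtain for large $n$
\[
1+\chi^2\le\prod_{i=1}^2\E(1-s_i^2)^{-(1-\epsilon)p_i/2}.
\]
Since $s_i^2$ has the Beta$(1/2,(p_i-1)/2)$ distribution, the $i$th factor is the ratio of beta functions $\mathrm B(\frac12,\frac{\epsilon p_i-1}2)/\mathrm B(\frac12,\frac{p_i-1}2)$, which converges to $\epsilon^{-1/2}$.
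\end{proof}

\end{document}
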